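# Embeddings of the Complex of Curves into Complexes of Larger Dimension

Claude

*Autonomous unpublished manuscript*

## §1. Introduction

Let $\Sigma=\Sigma_{g,n}$ be a compact connected orientable surface of genus $g$ with $n$ boundary components. A *curve* is an isotopy class of simple loops that are neither null-homotopic nor boundary parallel, and $\mathcal S(\Sigma)$ is the set of curves. Two curves are *disjoint* if they are distinct and their intersection number $I$ is zero. The sets of pairwise disjoint curves are the simplexes of Harvey's complex $\mathcal C(\Sigma)$ [Ha]. A maximal simplex has $\xi(\Sigma)=3g+n-3$ vertices.

A map $\phi:\mathcal S(\Sigma)\to\mathcal S(\Sigma')$ *preserves disjointness* if it takes disjoint pairs to disjoint pairs. It need not be injective. We call $\phi$ *proper* if, for every $\gamma\in\mathcal S(\Sigma')$, the set $\{\alpha: I(\phi(\alpha),\gamma)=0\}$ is bounded in $\mathcal C(\Sigma)$. Quasi-isometric embeddings and coarse embeddings are proper. So is any map that takes filling pairs to filling pairs.

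Ivanov [Iv], Korkmaz [Ko] and Luo [Lu] proved that the automorphisms of $\mathcal C(\Sigma)$ come from homeomorphisms when $\xi(\Sigma)\ge2$ and $\Sigma\neq\Sigma_{1,2}$. This has been extended to superinjective maps ([Ir1], [BM]), locally injective maps [Sh], finite subcomplexes [AL], maps preserving disjointness ([He], [Ir2]), and quasi-isometries [RS2].

None of these results allows $\xi(\Sigma')>\xi(\Sigma)$. In that range there are new maps. Rafi and Schleimer [RS1] obtained quasi-isometric embeddings by puncturing a closed surface and by passing to covers. They asked for a classification of all quasi-isometric embeddings between curve complexes ([RS1], Problem 1.1).

The aim of this paper is to let the complexity grow by a definite proportion. In this range we solve that problem for maps preserving disjointness. Write $\hat\Sigma'$ for the closed surface obtained by capping the boundary of $\Sigma'$ with discs, and $\hat\phi(\alpha)$ for the class of $\phi(\alpha)$ in $\hat\Sigma'$.

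**Theorem.** *There is a universal constant $c>0$ with the following property. Let $\Sigma=\Sigma_{g,n}$ and $\Sigma'=\Sigma_{g',n'}$ satisfy*
$$\xi(\Sigma)\ge 2,\qquad \xi(\Sigma')\le(1+c)\,\xi(\Sigma).$$
*Suppose that $\phi:\mathcal S(\Sigma)\to\mathcal S(\Sigma')$ preserves disjointness and is not an isomorphism of curve complexes.*

*(a) If $\phi$ is proper, then $n=0$, $(g',n')=(g,1)$, and $\hat\phi$ is induced by a homeomorphism $\Sigma\to\hat\Sigma'$.*

*(b) In all cases, $\phi$ is induced on a collection of curves filling $\Sigma$ by an embedding of $\Sigma$ into $\Sigma'$, where an open disc is first removed from $\Sigma$ if $n=0$. In particular $g'\ge g$.*

*(c) If $n=0$ and $g'=g$, there is a homeomorphism $h:\Sigma\to\hat\Sigma'$ such that, for every non-separating curve $\alpha$, the class $\hat\phi(\alpha)$ is either $h(\alpha)$ or null-homotopic.*

The maps in (a) are isometric embeddings, since capping does not increase distance, and there are uncountably many of them [RS1]. So (a) also lists all isometric embeddings in this range.

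The linear bound has the best possible order. Take an unbranched double cover of a closed surface, and send each curve to one component of its preimage. This map preserves disjointness, is a quasi-isometric embedding [RS1], and doubles $\xi$. Hence (a) fails for $c=1$. Our constant is very small, and we do not determine the best one. Nor do we treat quasi-isometric embeddings that fail to preserve disjointness.

The exception in (c) does occur. As in an example of Shackleton [Sh], one may puncture $\Sigma$ at two nearby points and send a single curve to the loop around them.

For homomorphisms of mapping class groups, rigidity in a linear range is due to Aramayona and Souto [AS]. Here no equivariance is available, and we begin with a count. If $m=\xi(\Sigma')-\xi(\Sigma)$, then $\phi$ is induced by an embedding on all but $m$ members of any family of disjoint subsurfaces of complexity at least four. By trying many disjoint candidates, we build a spine of $\Sigma$ all of whose small pieces are of this kind. Their embeddings fit together, which gives (b). If the image of the spine misses a curve of $\Sigma'$, we move the spine to infinity in $\mathcal C(\Sigma)$ while its image continues to miss that curve. This contradicts properness.

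The paper is organized as follows. In §2 we recall the case of equal complexity and make the count. In §3 we construct spines, and in §4 we move them. The theorem is proved in §5.

## §2. Preliminaries

### 2.1. Notations and conventions

A *hole* is a component of $\partial\Sigma$. A *collar* is an annulus having a hole as one boundary component. For a connected incompressible subsurface $X$, we regard $\mathcal S(X)$ as a subset of $\mathcal S(\Sigma)$. A curve *misses* a subsurface if it can be isotoped off it, and otherwise *cuts* it.

The *size* of $X$ is its genus plus the number of holes of $\Sigma$ in $X$. A *leaf* is a subsurface cut off by one separating curve, called its *rim*. If disjoint leaves are joined by disjoint arcs in the pattern of a tree, a regular neighborhood of the union is a leaf, provided its rim is essential. Its size is the sum of their sizes.

We use the following known results.

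**Theorem (Shackleton).** *If $\xi(X)=\xi(Z)\ge2$, a simplicial map $\mathcal C(X)\to\mathcal C(Z)$ that is injective on the star of each vertex is an isomorphism. If $\xi(X)\ge4$, it is induced by a homeomorphism.*

This is [Sh], Theorem 3, together with the isomorphisms $\mathcal C(\Sigma_{1,2})\cong\mathcal C(\Sigma_{0,5})$ and $\mathcal C(\Sigma_{2,0})\cong\mathcal C(\Sigma_{0,6})$ of [Lu].

**Theorem (Irmak [Ir2]).** *In genus at least two, a self-map of the set of non-separating curves that preserves disjointness is induced by a homeomorphism.*

Let $X$ be a proper connected incompressible subsurface with $\xi(X)\ge1$. For curves cutting $X$, let $d_X$ be the distance between their subsurface projections to $\mathcal C(X)$.

**Theorem (Masur–Minsky [MM]).** *There is a constant bounding $d_X(\alpha,\beta)$ whenever $\alpha$ and $\beta$ are joined by a geodesic of $\mathcal C(\Sigma)$ all of whose vertices cut $X$. In particular it bounds $d_X$ on disjoint pairs that cut $X$.*

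### 2.2. Equal complexity

The next lemma is essentially known ([He], [Ir2]). We derive the form we need from Luo's pentagon lemmas and the adjacency argument of [BM] and [Sh].

**Lemma 2.1.** *Let $\xi(X)\ge2$, and let $\phi:\mathcal S(X)\to\mathcal S(\Sigma')$ preserve disjointness. Suppose that a multicurve $Q$ with $\xi(\Sigma')-\xi(X)$ components is disjoint from every $\phi(\alpha)$. Then $\phi$ is an isomorphism onto the curve complex of a component of $\Sigma'-Q$. If $\xi(X)\ge4$, it is induced by a homeomorphism onto that component.*

*Proof.* By Shackleton's theorem, it suffices to show that the image lies in one component, of complexity $\xi(X)$, and that $\phi$ is injective on stars.

Let $\xi(X)=2$. The graph $\mathcal C(X)$ contains a pentagon, so it does not map to a bipartite graph. Hence $\Sigma'-Q$ has a component of complexity two, and we may regard $\phi$ as a self-map of $\mathcal C(\Sigma_{0,5})$.

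We use the notation of [Lu]. The relation $\alpha\perp_0\beta$ means $I(\alpha,\beta)=2$, and it makes each vertex link into a Farey graph. The curves $\alpha\beta$ and $\beta\alpha$ are the third vertices of the two Farey triangles on the edge $\{\alpha,\beta\}$.

Every such edge extends to a pentagon $\alpha_1,\dots,\alpha_5$, with $\alpha_i$ disjoint from $\alpha_{i+2}$. There are no triangles in $\mathcal C(\Sigma_{0,5})$, so the image is again a pentagon. By [Lu], Lemma 4.2, $\phi$ preserves $\perp_0$. It therefore maps $E_i=\{\alpha_i\alpha_{i+1},\alpha_{i+1}\alpha_i\}$ into the corresponding pair of the image pentagon.

By [Lu], Lemma 5.5, disjointness matches $E_i$ bijectively with $E_{i+1}$. One circuit of the pentagon interchanges the two elements of $E_1$:
$$\alpha_1\alpha_2,\ \alpha_3\alpha_2,\ \alpha_3\alpha_4,\ \alpha_5\alpha_4,\ \alpha_5\alpha_1,\ \alpha_2\alpha_1 .$$
The same holds in the image, so $\phi(\alpha_1\alpha_2)\ne\phi(\alpha_2\alpha_1)$. Thus on each link $\phi$ is a map of Farey graphs that folds no two adjacent triangles. Such a map is injective.

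Now let $\xi(X)\ge3$ and use induction. The lemma applies to each connected incompressible $X_0\subset X$ with $2\le\xi(X_0)<\xi(X)$: add to $Q$ the image of a maximal multicurve of $X$ missing $X_0$.

Two curves of a pants decomposition that lie on a common pair of pants belong to such an $X_0$ of complexity two. So their images lie in the same component of $\Sigma'-Q$. The whole decomposition therefore maps into one component. This component has complexity $\xi(X)$, and the others are pairs of pants. Finally, two intersecting curves in a star lie in some $X_0$ as above, so their images are distinct. $\square$

### 2.3. Standard leaves

Fix $\phi$ as in the theorem, and put $\xi=\xi(\Sigma)$ and $m=\xi(\Sigma')-\xi$. The image of a pants decomposition shows that $m\ge0$. Since $\phi$ is not an isomorphism, Lemma 2.1 gives $m\ge1$.

All constants in the notation $O(m)$ are universal. The size of $\Sigma$ is at least $\xi/3$. By taking $c$ small, we may assume that it exceeds any fixed multiple of $m$.

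A leaf $Z$ of size at least four is *standard* if some incompressible embedding $\iota_Z:Z\to\Sigma'$ induces $\phi$ on $\mathcal S(Z)$. The embedding $\iota_Z$ is unique up to isotopy. Indeed, its image is the subsurface filled by $\phi(\mathcal S(Z))$, and the extended mapping class group of $Z$ acts faithfully on $\mathcal S(Z)$ (see [Lu], §1). A leaf of size at least four inside a standard leaf is standard, with the restricted embedding.

**Lemma 2.2.** *In a family of disjoint leaves of size at least six, at most $m$ are not standard.*

*Proof.* Call the leaves $Z_i$. Each has $\xi(Z_i)\ge4$. Let $P$ be a maximal multicurve missing all of them, so that $|P|=\xi-\sum\xi(Z_i)$.

Let $Y_i$ be the subsurface filled by $\phi(\mathcal S(Z_i))$. An image curve that crosses no other curve of $\phi(\mathcal S(Z_i))$ is counted as an annular component of $Y_i$. Let $Q_i$ consist of the cores of these annuli and a pants decomposition of each other component. The image of a pants decomposition of $Z_i$ shows that $|Q_i|\ge\xi(Z_i)$.

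No curve of $Q_i$ crosses $\phi(P)$ or a curve of $Q_j$ with $j\neq i$. Nor do these multicurves have a common curve. A non-peripheral curve of a non-annular component of $Y_i$ crosses a curve of $\phi(\mathcal S(Z_i))$, and the remaining curves are images of pairwise disjoint curves. Hence
$$\sum\big(|Q_i|-\xi(Z_i)\big)\le m .$$
So $|Q_i|=\xi(Z_i)$ for all but $m$ indices. For such an index, complete $Q_i$ to a pants decomposition by a multicurve $Q$ missing $Y_i$. Lemma 2.1 shows that $Z_i$ is standard. $\square$

## §3. Frames and Spines

**3.1.** A *frame* $\Gamma$ is a finite family of disjoint leaves of size at least four, called its *vertices*, together with disjoint arcs joining their rims, called its *edges*. The interiors of the edges avoid the vertices. We require the resulting graph to be connected, with at least three vertices and with no loops or multiple edges.

Write $|\Gamma|$ for a regular neighborhood of the union of the vertices and edges. An edge $e$ and its two ends thicken to a leaf $Z_e$. A vertex, its edges and their other ends thicken to a leaf, called the *star* of the vertex. The frame is *good* if all its stars are standard.

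**Lemma 3.1.** *Let $\Gamma$ be a good frame.*

*(a) There is an embedding $j_\Gamma:|\Gamma|\to\Sigma'$ whose restriction to each star $Z$ is isotopic to $\iota_Z$. It is unique up to isotopy.*

*(b) A multicurve of $\Sigma'$ that has zero intersection with $\phi(\mathcal S(Z_e))$ for every edge $e$ can be isotoped off $j_\Gamma(|\Gamma|)$.*

*Proof.* Give $\Sigma'$ a hyperbolic metric with geodesic boundary. For a standard leaf $Z$, let $Z'$ be the open subsurface with geodesic frontier that represents $\iota_Z(Z)$. It is filled by the geodesics of $\phi(\mathcal S(Z))$. So disjoint standard leaves give disjoint subsurfaces.

For a vertex $V$, let $V^*$ be $V'$ together with its rim, with thin neighborhoods of its other boundary geodesics removed. For an edge $e$ from $V$ to $W$, there is a pair of pants in $Z_e'$ between $V'$ and $W'$. Let $e^*$ be the common perpendicular of the two rims in this pair of pants.

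The surfaces $V^*$ are disjoint. If $U$ is not an end of $e$, then $U$ and $Z_e$ are disjoint, so $e^*$ avoids $U^*$. If $e$ and $f$ have no common end, then $Z_e$ and $Z_f$ are disjoint, and so are $e^*$ and $f^*$. If they have a common end, then $e^*$ and $f^*$ are the straightened images of disjoint non-parallel arcs under the embedding of one star. So they are again disjoint.

Call an embedding *straight* if it takes each vertex $V$ to $V^*$ and each edge $e$ to $e^*$. Straighten the embedding of each star. Define $j_\Gamma$ on $V$ and the adjacent halves of the thickened edges by the embedding of the star of $V$.

For an edge $e$ from $V$ to $W$, the embeddings of the two stars are isotopic on $Z_e$. They have the same orientation character, so the half-edges can be matched. Being straight, they also agree on $W$ up to an isotopy preserving the end of $e$. Hence $j_\Gamma$ has the required restriction to each star. Any other embedding with these restrictions can be made straight, and it then agrees with $j_\Gamma$ up to isotopy on each vertex with its half-edges. This proves (a).

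A geodesic as in (b) avoids every $Z_e'$. The union of these open sets contains all $V^*$ and $e^*$, which proves (b). $\square$

**3.2.** A *block* is a leaf of size $24$. A leaf $A$ is *regular* if it is given with disjoint blocks whose sizes add up to its own size, and every leaf in $A$ of size between $4$ and $96$ is standard. The complement of the blocks in $A$ is then planar. A standard block is *clean* if its embedding takes each hole of $\Sigma$ in it to a boundary parallel loop of $\Sigma'$.

**Lemma 3.2.** *Let $X$ be a proper connected incompressible subsurface of size at least $300m$. Then $X$ contains a regular leaf $A$ with $\operatorname{size}(X)-\operatorname{size}(A)=O(m)$. If $\operatorname{size}(\Sigma)-\operatorname{size}(X)\le300m$, we may also take all blocks of $A$ to be clean.*

*Proof.* Take a maximal family of disjoint non-standard leaves of size $96$ in $X$. By Lemma 2.2 it has at most $m$ members. In its complement in $X$, choose a leaf $A$ whose size is divisible by $24$ and as large as possible. Every leaf of size $96$ in $A$ is standard by maximality, and every smaller leaf in $A$ lies in one of these. So $A$ is regular for any choice of blocks.

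For the last statement, join the blocks in a row inside $A$. This is a good frame, so Lemma 3.1 embeds $A$ in $\Sigma'$. No hole goes to a null-homotopic loop. After adding a disc along the image of the rim if necessary, we get an incompressible subsurface of complexity at least $\xi(A)-1=\xi(\Sigma')-O(m)$. Only $O(m)$ of its boundary components can be essential in $\Sigma'$. So only $O(m)$ blocks are not clean. Replace $A$ by a leaf in $A$ containing just the other blocks. $\square$

**Lemma 3.3.** *Let $A$ be a union of disjoint regular leaves, each with at least $4(r+m)$ blocks. Let $a_1,\dots,a_r$ be disjoint arcs outside $A$, with ends on its rims, such that $A\cup a_1\cup\dots\cup a_r$ is connected. Then there is a good frame $\Gamma$ with the following properties.*

1. *Its vertices are the blocks of $A$, and each has valence at most three.*
2. *Each edge lies in $A$, or leaves $A$ in a single arc parallel to some $a_i$.*
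3. *$|\Gamma|$ is isotopic to a regular neighborhood of $A\cup a_1\cup\dots\cup a_r$.*

*Proof.* Treat the arcs in turn. Take a parallel copy of $a_i$ disjoint from everything constructed so far. Prolong its ends inside $A$ to unused blocks $U$ and $U'$, and join these inside $A$ to further unused blocks $V$ and $V'$. This can be done disjointly from the earlier constructions. Their parts in $A$ are chains of two blocks, each attached to a rim at one point, so they do not disconnect the planar part of any leaf.

The chain $V,U,U',V'$ thickens to a leaf of size $96$. If it is standard, accept it. Otherwise reject it, leave it in place, and try another copy of $a_i$. All these leaves are disjoint, so Lemma 2.2 allows at most $m$ rejections in total. Hence there are enough blocks to accept one chain for each arc.

Now erase the edges of the rejected chains. In each leaf of $A$, join in a row all blocks that are not the middle blocks of an accepted chain, using arcs that avoid the accepted edges. Properties 1–3 hold. The star of a middle block lies in an accepted leaf. Every other star lies in $A$ and has size at most $96$. So the frame is good. $\square$

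**3.3.** The components of $\Sigma-\operatorname{int}|\Gamma|$ are the *faces* of $\Gamma$. A *spine* is a good frame whose vertices are clean blocks of valence at most three, and whose faces are as follows: one disc if $n=0$, and collars if $n>0$. So $|\Gamma|$ is a copy of $\Sigma$, with a disc removed if $n=0$.

**Corollary 3.4.** *Let $A$ be a regular leaf with clean blocks. Suppose that the complementary leaf $B$ has size $O(m)$, and contains a hole if $n>0$. Take any system of disjoint arcs, with ends on the rim, that cuts $B$ into discs and collars. Then there is a spine whose vertices are the blocks of $A$, and each of whose edges lies in $A$ or crosses $B$ once, parallel to an arc of the system.*

*In particular, spines exist.*

*Proof.* As long as an arc separates a disc region from a different region, delete it. We end with a single disc or with collars only. By Euler characteristic, at most $2\operatorname{size}(B)$ arcs remain. Apply Lemma 3.3.

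For existence, apply Lemma 3.2 to the complement of a leaf of size two, chosen to contain a hole if $n>0$. $\square$

## §4. A Basic Property of Proper Maps

Let $\Gamma$ be a spine and write $j=j_\Gamma$. Let $Y(\Gamma)$ be the union of $j(|\Gamma|)$ and the discs bounded by its null-homotopic boundary components. It is a connected incompressible subsurface of $\Sigma'$, considered up to isotopy. The aim of this section is the following result.

**Proposition 4.1.** *If $\phi$ is proper, then $Y(\Gamma)=\Sigma'$ for every spine $\Gamma$.*

For a face $F$, let $\delta_F$ be its common boundary with $|\Gamma|$. Call $F$ *essential* if $j(\delta_F)$ represents a curve of $\Sigma'$. Since the blocks are clean, every essential boundary curve of $Y(\Gamma)$ comes from an essential face.

The edges divide the rim of each block into at most three *corners*, each lying along one face. Choose six disjoint leaves of size four in each block, and call them *posts*. Assign to each corner a red post and a blue post, and join them to the corner by *tethers*, which are disjoint arcs in the block.

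List the red posts of a face $F$ in the cyclic order of their corners. Join each to the next by an edge that follows the two tethers and $\delta_F$. This gives a frame $R$, a cycle of length at least three, which we call the *red fence* of $F$. Up to isotopy in $|\Gamma|$, the surface $|R|$ is a regular neighborhood of the union of $\delta_F$ with these posts and their tethers. Blue fences are defined in the same way. Fences of the same color are disjoint.

Each star of a fence lies in a star of $\Gamma$. Therefore:

$(*)$ *Every star $Z$ of the fence is standard, and $j|_Z$ is isotopic to $\iota_Z$.*

By Lemma 3.1(a), $(*)$ implies that $j_R$ is the restriction of $j$. Lemma 3.1(b) then gives
$$\alpha\text{ misses }|R|\quad\Longrightarrow\quad I\big(\phi(\alpha),j(\delta_F)\big)=0.\tag{1}$$

We may also form a fence from a subset of the posts of one color. The implication (1) holds whenever that fence satisfies $(*)$.

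**Lemma 4.2.** *We have $\xi(Y(\Gamma))\ge\xi-m$, and there are at most $4m$ essential faces. One can discard posts, keeping $(*)$, so that the fences of the essential faces have in total at most $25m$ posts of each color.*

*Proof.* The first inequality is clear if $n=0$, so let $n>0$. A face $F$ together with its red posts and tethers thickens to a leaf $D_F$. These leaves are disjoint. If $D_F$ is standard, the uniqueness in Lemma 3.1(a) shows that $j$ is isotopic to $\iota_{D_F}$ on the red fence. Then $j(\delta_F)$ is not null-homotopic. By Lemma 2.2, at most $m$ discs are added to form $Y(\Gamma)$, and the inequality follows.

Thus $\xi(\Sigma')-\xi(Y(\Gamma))\le2m$. So the boundary of $Y(\Gamma)$ represents at most $2m$ curves, each at most twice. This bounds the number of essential faces.

Consider a fence of length at least six. Five consecutive posts, with the four edges between them, thicken to a leaf $Z$. Suppose that $Z$ is standard. Applying the uniqueness in Lemma 3.1(a) to this chain of posts, we see that $j|_Z$ is isotopic to $\iota_Z$. Discard the middle post. The two stars that change lie in $Z$, so $(*)$ still holds.

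Repeat this as long as possible. A remaining fence of length $l\ge6$ then contains $\lfloor l/5\rfloor$ disjoint non-standard leaves. By Lemma 2.2, the essential faces have at most $5m+5\cdot4m$ posts of each color. $\square$

Suppose that $Y(\Gamma)\ne\Sigma'$, so that there is an essential face. Fix fences as in Lemma 4.2. Each essential face $F$, with its remaining posts and tethers of both colors, thickens to a leaf $L_F$. These leaves are disjoint, and their total size is at most $204m$. This bound is the same for every spine, which allows the construction below to be repeated.

Let $X(\Gamma)$ be the complement of the leaves $L_F$. For a fixed curve $\zeta$, put
$$d(\Gamma)=\min\{d_{\mathcal C(\Sigma)}(\zeta,\alpha):\alpha\text{ misses }X(\Gamma)\}.$$

**Lemma 4.3.** *If $Y(\Gamma)\neq\Sigma'$ and $d(\Gamma)\ge1$, there is a spine $\Gamma_1$ with $Y(\Gamma_1)\subset Y(\Gamma)$ and $d(\Gamma_1)>d(\Gamma)$.*

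*Proof.* Write $X=X(\Gamma)$ and $Y=Y(\Gamma)$. The curve $\zeta$ cuts $X$. Choose a leaf of size two in $X$ whose rim $\eta$ has $d_X(\zeta,\eta)$ very large. This can be arranged by applying a high power of a pseudo-Anosov map of $X$.

By Lemma 3.2, the complement of this leaf in $X$ contains a regular leaf $A$ with clean blocks, whose complementary leaf $B$ has size $O(m)$. The leaf $B$ contains every $L_F$. In particular it contains a hole if $n>0$.

*Step 1. The new spine.* We choose disjoint arcs in $B$ as follows.

- For each essential face $F$, take an arc outside all the leaves $L_F$ that cuts off a slightly enlarged copy of $L_F$.
- Near each post of $L_F$, take arcs with ends on the rim of $L_F$ that cut off the post and divide it into discs and collars. Prolong them disjointly, along the outside of the rim of $L_F$, to the rim of $B$.
- Divide the rest of $B$ into discs and collars by further arcs.

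These arcs cut $B$ into discs and collars. The arcs belonging to a red post miss all blue fences of essential faces. The arcs belonging to a blue post miss all red ones, and the other arcs miss both. Let $\Gamma_1$ be the spine given by Corollary 3.4.

*Step 2. $Y(\Gamma_1)\subset Y$.* For each edge $e$ of $\Gamma_1$, the leaf $Z_e$ misses all red fences or all blue fences of the essential faces of $\Gamma$. By (1), every curve in $\phi(\mathcal S(Z_e))$ has zero intersection with $\partial Y$. By Lemma 3.1(b), $Y(\Gamma_1)$ can be made disjoint from $\partial Y$.

By Lemma 4.2, each component of $\Sigma'-Y$ has complexity at most $2m$, while $\xi(Y(\Gamma_1))\ge\xi-m>2m$. So $Y(\Gamma_1)\subset Y$. In particular $Y(\Gamma_1)\neq\Sigma'$, and we may choose fences for $\Gamma_1$ and form $X(\Gamma_1)$.

*Step 3. A curve $\alpha$ that misses $X(\Gamma_1)$ cuts $X$.* The curve $\alpha$ lies in one of the leaves $L$ complementary to $X(\Gamma_1)$, possibly as its rim. Suppose that $\alpha$ misses $X$. Then it misses $A$, and hence all posts of $L$.

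The complement of the posts in $L$ is planar and contains at most one hole. So $\alpha$ is the rim of a leaf inside $L$ that contains a post. Since $A$ is connected, contains that post, and is missed by $\alpha$, this leaf contains $A$. This is impossible, because $\operatorname{size}(L)\le204m<\operatorname{size}(A)$.

*Step 4. $d(\Gamma_1)>d(\Gamma)$.* Let $\alpha$ and $L$ be as in Step 3. Consider the four curves $\alpha$, the rim of $L$, the rim of a post of $L$, and $\eta$. Consecutive ones have zero intersection. The first three cut $X$ by Step 3, and so does $\eta$. Hence $d_X(\alpha,\eta)$ is bounded independently of the choice of $\eta$, and $d_X(\zeta,\alpha)$ is large.

By the Masur–Minsky theorem, a geodesic from $\zeta$ to $\alpha$ has a vertex that misses $X$. This vertex is not $\alpha$. So $d_{\mathcal C(\Sigma)}(\zeta,\alpha)>d(\Gamma)$. $\square$

*Proof of Proposition 4.1.* Suppose that $Y(\Gamma)$ has an essential boundary curve $\gamma$. Choose $\zeta$ cutting $X(\Gamma)$. Lemma 4.3 gives spines $\Gamma_1,\Gamma_2,\dots$ with $Y(\Gamma_k)\subset Y(\Gamma)$ and $d(\Gamma_k)>k$.

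Let $\alpha_k$ be the rim of a remaining post of an essential face of $\Gamma_k$. It misses $X(\Gamma_k)$, so its distance from $\zeta$ exceeds $k$. It is also a curve of a block of $\Gamma_k$, so $\phi(\alpha_k)$ lies in $Y(\Gamma_k)$. Thus $I(\phi(\alpha_k),\gamma)=0$ for all $k$, and $\phi$ is not proper. $\square$

## §5. Proof of the Main Theorem

*Proof of (b).* Take a spine $\Gamma$, which exists by Corollary 3.4. The curves of the leaves $Z_e$ fill $\Sigma$, and $j_\Gamma$ induces $\phi$ on them. $\square$

For (c), assume that $\Sigma$ is closed and $g'=g$. The map $\hat\phi$ takes disjoint curves to classes with zero intersection, but some of its values may be null-homotopic. We shall fill in those values.

Let $k$ be a sufficiently large universal multiple of $m$. We may assume $g\ge3k+4$. Call a multicurve $D$ *wide* if it consists of one, two or three non-separating curves and every component of $\Sigma-D$ has genus at least $k$.

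**Lemma 5.1.** *For each wide $D$ there is a homeomorphism $h_D:\Sigma\to\hat\Sigma'$ with the following property. For every $D_0\subset D$, the map $\hat\phi$ agrees with $h_D$ on a collection of curves filling $\Sigma-D_0$. Each of these curves lies in a leaf of size $48$ disjoint from $D_0$.*

*Proof.* Choose a regular leaf in each component of $\Sigma-D$ by Lemma 3.2. Let $A$ be their union. Take $O(m)$ arcs disjoint from $D$ that cut $\Sigma-A$ into annular neighborhoods of the curves of $D$. Add one arc across each annulus.

Lemma 3.3 gives a good frame $\Gamma$ whose faces are discs. The surface $j_\Gamma(|\Gamma|)$ has genus $g$, so its complement in $\hat\Sigma'$ also consists of discs. Hence $j_\Gamma$ extends to a homeomorphism $h_D$. For the required collection, take the curves of the leaves $Z_e$, where $e$ runs over the edges that do not cross $D_0$. $\square$

Suppose that $D_0\subset D$ separates $\Sigma$, and let $X$ be a component of $\Sigma-D_0$. The essential classes in $\hat\phi(\mathcal S(X))$ include a collection filling $h_D(X)$. They also have zero intersection with collections filling the images of the other components. So they fill exactly $h_D(X)$.

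Thus $\Psi(X)=h_D(X)$ depends only on $X$, and not on $D$ or $h_D$. If $X\subset X^+$ and both subsurfaces are of this kind, then $\Psi(X)\subset\Psi(X^+)$.

**Lemma 5.2.** *For each non-separating curve $\alpha$ there is a curve $H(\alpha)$ such that $h_D(\alpha)=H(\alpha)$ for every wide $D$ containing $\alpha$.*

*Proof.* We check invariance on generators, following Putman [Pu].

Cut $\Sigma-\alpha$ into a row of two-holed tori $T_1,\dots,T_{g-1}$ by curves homologous to $\alpha$. The pure mapping class group $G$ of $\Sigma-\alpha$ is generated by Dehn twists each supported in some $T_i\cup T_{i+1}$; the usual generators have this form ([FM], §4.4).

Choose two of the cutting curves, $\beta$ and $\gamma$, so that $E=\{\alpha,\beta,\gamma\}$ cuts $\Sigma$ into three pieces of genus greater than $k$. Let $X$ be the piece between $\alpha$ and $\beta$, and let $W$ be the piece between $\gamma$ and $\alpha$. For $f\in G$ put $H_f=h_{fE}(\alpha)$. This is the unique common boundary curve of $\Psi(fX)$ and $\Psi(fW)$.

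We claim that $H_{ft}=H_f$ for each generator $t$. This is clear if $t$ fixes $E$. Otherwise, by symmetry, we may assume that $t$ is supported in the two tori adjacent to $\beta$. Then $tW=W$. Enlarge $X$ by one torus across $\beta$, to get a piece $X^+$ containing both $X$ and $tX$. The boundary curves of $X^+$ and $W$ again form a wide triple. So exactly one boundary curve of $\Psi(fW)$ lies in $\Psi(fX^+)$. Both $H_f$ and $H_{ft}$ are such curves, which proves the claim.

Call the common value $H(\alpha)$. Every leaf of size $48$ disjoint from $\alpha$ lies in some $fX$. So the images of its curves have zero intersection with $H(\alpha)$. Now let $D$ be wide and contain $\alpha$. By Lemma 5.1 with $D_0=\{\alpha\}$, such images fill the complement of $h_D(\alpha)$. Hence $H(\alpha)=h_D(\alpha)$. $\square$

*Proof of (c).* Each $H(\alpha)$ is non-separating. We show that $H$ preserves disjointness. Let $\alpha$ and $\beta$ be disjoint non-separating curves. If $\{\alpha,\beta\}$ is wide, then $H(\alpha)$ and $H(\beta)$ are disjoint by Lemma 5.2.

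Otherwise $\alpha\cup\beta$ separates, and one side has genus less than $k$. On the other side choose a curve $\gamma$, homologous to both, such that $\{\alpha,\gamma\}$ and $\{\beta,\gamma\}$ are wide. Let $X$ be the side of $\alpha\cup\gamma$ not containing $\beta$. Let $X^+$ be the side of $\beta\cup\gamma$ containing $X$. Then $\Psi(X)\subset\Psi(X^+)$, and these subsurfaces have different genera. Their boundaries are $H(\alpha)\cup H(\gamma)$ and $H(\beta)\cup H(\gamma)$. So $H(\alpha)$ and $H(\beta)$ are distinct and have zero intersection.

By Irmak's theorem, $H$ is induced by a homeomorphism $h:\Sigma\to\hat\Sigma'$. Let $\alpha$ be non-separating. By Lemmas 5.1 and 5.2, $\hat\phi(\alpha)$ has zero intersection with a collection of curves filling the complement of $h(\alpha)$. So it is $h(\alpha)$ or null-homotopic. $\square$

*Proof of (a).* Let $\phi$ be proper and let $\Gamma$ be a spine. By Proposition 4.1, $\Sigma'$ is homeomorphic to $|\Gamma|$ with some boundary components capped by discs. Hence $g'=g$ and $n'\le\max(n,1)$. Since $m\ge1$, we get $n=0$ and $n'=1$.

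No curve of $\Sigma_{g,1}$ becomes null-homotopic when the boundary is capped. By (c), $\hat\phi$ therefore agrees with a homeomorphism $h$ on all non-separating curves. If $\alpha$ is separating, the non-separating curves disjoint from it fill both of its sides. So $\hat\phi(\alpha)$ misses both sides of $h(\alpha)$, and must equal $h(\alpha)$. $\square$
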